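\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand\Q{{\mathbb{Q}}}
\newcommand\R{{\mathbb{R}}}
\newcommand\C{{\mathbb{C}}}
\newcommand\PP{{\mathbb{P}}}
\newcommand\OO{{\mathcal{O}}}
\newcommand\Sieg{{\mathfrak{S}}}
\newcommand\wh{\widehat}
\newcommand\wt{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{K\"ahler groups are projective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q15, 14F35 (Primary); 32J27, 14D07 (Secondary)}


\begin{abstract}
We prove that the fundamental group of every compact K\"ahler manifold is the
fundamental group of a smooth complex projective variety. We first show this
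for manifolds that fiber over a projective variety in such a way that the
fundamental group of a smooth fiber has virtually abelian image. The general
case then follows from the recent solution of Campana's abelianity conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A group is called {\it K\"ahler} if it is the fundamental group of a compact
K\"ahler manifold, and {\it projective} if this manifold can be taken to be a
smooth complex projective variety (see \cite{abckt} for background). Kodaira
\cite{kod} proved that every compact K\"ahler surface deforms to a projective
one. In dimension four and above, Voisin \cite{voi} found compact K\"ahler
manifolds that are not even homotopy equivalent to projective manifolds. Her
obstruction lies in the cohomology ring, and it does not decide whether every
K\"ahler group is projective.

This long-standing question is the Kodaira problem for fundamental groups (see
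\cite[Ch.~1]{abckt} and the introduction of \cite{chl}). Campana, Claudon and
Eyssidieux \cite{cce} showed that a K\"ahler group which is linear over $\C$
has a projective subgroup of finite index, and Claudon \cite{cla} showed that
the group is itself projective. Claudon, H\"oring and Lin \cite{chl} gave a
positive answer for compact K\"ahler threefolds, and for compact K\"ahler
manifolds $X$ of algebraic dimension $a(X)=\dim X-1$. We answer the question
in general (see Theorem \ref{main}):

\begin{theorem}\label{th-a}
Every K\"ahler group is projective.
\end{theorem}

The proof uses one result that is so far available only as a preprint. This is
the solution by OpenAI \cite{oai} of Campana's abelianity conjecture, stated
in Theorem \ref{abel} below. We use it as a black box, and only in Section
\ref{se-main}.

There are no hyperplane sections on a general K\"ahler manifold, and no models
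over number fields. By Theorem \ref{th-a}, both are nevertheless available for
the study of its fundamental group:

\begin{cor}\label{cor-a}
Every K\"ahler group is the fundamental group of a smooth complex projective
surface defined over a number field.
\end{cor}

In particular, restrictions on projective groups obtained by arithmetic
methods, such as the integrality theorem of Esnault and Groechenig \cite{eg},
hold for all K\"ahler groups.

Most of the paper is devoted to the next statement, which is independent of
\cite{oai} (see Theorem \ref{quot} and Corollary \ref{vab}). It makes no
assumption on the complex structure of the fibers or on how they degenerate.

\begin{theorem}\label{th-b}
Let $X$ be a compact K\"ahler manifold and let $f:X\longrightarrow B$ be a
holomorphic map with connected fibers onto a projective variety. Put
$G=\pi_1(X)$, and let
\begin{itemize}
\item $N\subset G$ be the image of the fundamental group of a smooth fiber,
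\item $M\subset N$ be a subgroup of finite index that is normal in $G$, and
\item $R$ be the kernel of $M\longrightarrow H_1(M,\Q)$.
\end{itemize}
Then $G/R$ is projective. In particular, if $N$ is virtually abelian, then $G$
is projective.
\end{theorem}

Combined with published results alone, Theorem \ref{th-b} shows that
$\pi_1(X)$ is projective whenever $a(X)\geq \dim X-3$, and whenever the
canonical bundle of $X$ is semiample. It also gives back the linear case (see
Section \ref{se-ex}).

The plan of the proof has a parallel in the work of Biswas and Mj \cite{bm} on
one-relator K\"ahler groups. In \cite[Section 4]{bm} the manifold is fibered
over a curve and the multiple fibers are removed. This yields a group extension
with finitely generated kernel, which is then controlled by a cohomological
argument. The groups that survive are realized in \cite[Section 5.3]{bm} by
projective torus fibrations, built without reference to the original manifold.
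We carry out analogous steps over a base of any dimension. In contrast to
\cite{cce,cla,chl}, we do not deform a model of $X$.

Over a curve, multiple fibers are removed by passing to a finite cover. We
cannot do this: it would change the group, and projective groups need not be
residually finite \cite{tol}. In Section \ref{se-base} we use instead the
covering with group $Q=G/M$, which is usually infinite. It fibers over a
complex space on which $Q$ acts with finite stabilizers, and from this action
we construct a projective surface $S$ with fundamental group $Q$.

Section \ref{se-ker} concerns the lattice $A=M/R$. The K\"ahler class forces
$G/R$ to embed with finite index in $A\rtimes Q$. A harmonic metric then shows
that $A$ inherits a Hodge structure from each smooth fiber. After a
perturbation, these Hodge structures define an abelian scheme over $S$. The
variety we want is a finite cover of this abelian scheme.

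\section{Preliminaries}

Manifolds are connected and varieties are irreducible. If $T$ is a proper
closed analytic subset of a complex manifold $X$, then
$\pi_1(X\setminus T)\longrightarrow\pi_1(X)$ is surjective, and it is bijective
when $T$ has codimension at least two. Blowing up a submanifold of a compact
K\"ahler manifold gives a compact K\"ahler manifold with the same fundamental
group. Subgroups of finite index in projective groups are projective. A
properly discontinuous action is allowed to have finite stabilizers and a
finite kernel.

\begin{defn}\label{fib}
A {\it fibration} is a holomorphic map $f:X\longrightarrow B$ from a compact
K\"ahler manifold onto a projective variety, whose general fiber is connected.
Let $B^0\subset B$ be a smooth dense Zariski open set over which $f$ is a
submersion, and let $F$ be a fiber over $B^0$. The image $N$ of $\pi_1(F)$ in
$G=\pi_1(X)$ is the {\it fiber group} of $f$.
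\end{defn}

Put $X^0=f^{-1}(B^0)$. The sequence
$\pi_1(F)\to\pi_1(X^0)\to\pi_1(B^0)\to 1$ is exact, and $\pi_1(X^0)$ surjects
onto $G$. Hence $N$ is a finitely generated normal subgroup of $G$,
independent of $F$, and there is a surjection
$$
\mu\,:\,\pi_1(B^0)\,\longrightarrow\, G/N\, .
$$

The {\it algebraic dimension} $a(X)$ is the transcendence degree of the field
of meromorphic functions on $X$. After blowing up $X$, there is a fibration
$X\longrightarrow B$ that identifies this field with $\C(B)$. It is called an
{\it algebraic reduction} \cite[Section 3]{ueno}. We refer to \cite{cam} for
the definition of a {\it special} manifold. All we need to know about this
notion is contained in the next two theorems.

\begin{theorem}\label{special}
\mbox{}
\begin{enumerate}
\item The very general fiber of an algebraic reduction of a compact K\"ahler
manifold is special \cite[Theorem 2.39]{cam}.
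\item If $F$ is a special compact K\"ahler manifold, then every homomorphism
$\pi_1(F)\longrightarrow\GL_r(\C)$ has virtually abelian image
\cite[Theorem 7.8]{cam}.
\item If moreover $\dim F\leq 3$, then $\pi_1(F)$ is virtually abelian
\cite{cc}.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{oai}]\label{abel}
Every special compact K\"ahler manifold has virtually abelian fundamental
group.
\end{theorem}

The surface $S$ will be obtained from the following two results.

\begin{theorem}[{\cite[Section 13]{bim}, \cite{wlo}}]\label{res}
Let a discrete group act holomorphically, properly discontinuously and
cocompactly on a reduced complex space $T$. Let $T^0\subset T$ be a smooth
dense invariant open subset with analytic complement. Then finitely many
successive blow-ups along invariant centers disjoint from $T^0$ turn $T$ into a
smooth space in which the complement of $T^0$ is a normal crossing divisor.
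\end{theorem}

This is the usual equivariant form of canonical resolution and
principalization. These algorithms are finite over a relatively compact open
set, which we choose so that its translates cover $T$. They commute with local
isomorphisms, so each center extends to an invariant center.

\begin{theorem}[{\cite[Part II, Sections 1.2 and 5.1]{gm}}]\label{lef}
Let $U\subset\PP^r$ be a smooth quasiprojective variety of dimension
$n\geq 2$, and let $S$ be its intersection with a general linear subspace of
codimension $n-2$. Then $S$ is a smooth connected surface, and
$\pi_1(S)\longrightarrow\pi_1(U)$ is an isomorphism.
\end{theorem}

Next, let $(V,\nabla)$ be a flat complex vector bundle of rank $r$ with a
Hermitian metric. There is a unique decomposition
$$
\nabla\,=\,\partial+\bar\partial+\theta+\bar\theta
$$
in which $\partial+\bar\partial$ is a unitary connection, split into types,
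$\theta$ is an endomorphism-valued $(1,0)$-form, and $\bar\theta$ is its
adjoint. The metric is an equivariant map from the universal cover to
$\GL_r(\C)/{\rm U}(r)$, and $\theta+\bar\theta$ is, up to a constant factor,
the differential of this map. The connection
$$
\nabla^-\,=\,\partial+\bar\partial-\theta-\bar\theta
$$
satisfies
$d\langle v,w\rangle=\langle\nabla v,w\rangle+\langle v,\nabla^-w\rangle$. It
is therefore flat, and its monodromy is the conjugate dual of the monodromy of
$\nabla$.

\begin{theorem}[{\cite{cor}, \cite[Sections 1 and 2]{sim}}]\label{harm}
A flat bundle $(V,\nabla)$ with semisimple monodromy on a compact K\"ahler
manifold $X$ has a metric whose associated map is pluriharmonic. For this
metric, every class in $H^1(X,V)$ is represented by a form annihilated by both
$\bar\partial+\theta$ and $\partial+\bar\theta$.
\end{theorem}

For a real symplectic vector space $(H,\Omega)$, the {\it Siegel space}
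$\Sieg(H,\Omega)$ is the set of Lagrangian subspaces $L\subset H_\C$ such that
$i\Omega(v,\bar v)>0$ for all nonzero $v\in L$. It is biholomorphic to the set
of complex symmetric matrices of size $\frac12\dim H$ and of operator norm less
than one.

\begin{theorem}[{\cite[4.4.3]{del2}}]\label{absch}
Let $S$ be a smooth projective variety with universal cover $\wt S$, and let
$Q=\pi_1(S)$ act on a free abelian group $A$ of finite rank. Let $\Omega$ be a
$Q$-invariant rational symplectic form on $H=\Hom(A,\R)$, and let
$s\mapsto L_s$ be a $Q$-equivariant holomorphic map
$\wt S\longrightarrow\Sieg(H,\Omega)$. Then the tori $L_s^*/A$ form a polarized
abelian scheme over $S$.
\end{theorem}

The total space of this abelian scheme is a smooth projective variety. It is
diffeomorphic to $(\wt S\times A_\R)/(A\rtimes Q)$, so its fundamental group is
$A\rtimes Q$.

\section{The Base Orbifold}\label{se-base}

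In this section and the next, $f:X\longrightarrow B$ is a fibration with fiber
group $N\subset G=\pi_1(X)$, and $M$ is a subgroup of finite index in $N$ that
is normal in $G$. We put
$$
Q\,=\,G/M\, ,\qquad \Phi\,=\,N/M\, .
$$
Thus $\Phi$ is a finite normal subgroup of $Q$, and $Q/\Phi=G/N$. We begin by
choosing a convenient model of $f$.

\begin{lemma}\label{model}
Without changing $G$ or $N$, we may assume the following:
\begin{enumerate}
\item $B$ is smooth of positive dimension, and all fibers of $f$ are connected.
\item $\Delta=B\setminus B^0$ is a normal crossing divisor.
\item There is a series
$1=\Pi_0\lhd\Pi_1\lhd\cdots\lhd\Pi_k=\pi_1(B^0)$ whose successive quotients
are finitely generated free groups.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying $X$ and $B$ by $\PP^1$, we may assume that $\dim B>0$. Shrink $B^0$
to a good neighborhood in the sense of Artin \cite[Sections 3 and 4]{art}. Then
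$B^0$ is an iterated topological fiber bundle whose fibers are smooth affine
curves, and this gives (3). Blow up $B$ outside $B^0$ so that $B$ is smooth and
(2) holds, and blow up $X$ along smooth centers outside $X^0$ so that $f$ is
again holomorphic. Since $B$ is normal and the general fiber is connected, all
fibers are connected.
\end{proof}

A coordinate polydisc $U\subset B$ will be called {\it adapted} if
$U\cap\Delta$ is a union of coordinate hyperplanes, possibly empty. The adapted
polydiscs cover $B$.

\begin{lemma}\label{local}
If $U$ is adapted, then $\pi_1(f^{-1}(U))$ has finite image in $Q$.
\end{lemma}

\begin{proof}
As $\Phi$ is finite, it is enough to consider the image in $G/N$. The manifold
$f^{-1}(U)$ is connected, and $\pi_1(f^{-1}(U\setminus\Delta))$ surjects onto
its fundamental group. So the image in question is
$\mu(\pi_1(U\setminus\Delta))$. The group $\pi_1(U\setminus\Delta)$ is abelian
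and is generated by the meridians of the components of $U\cap\Delta$. We must
show that $\mu(\gamma)$ has finite order for each such meridian $\gamma$.

Choose $x\in X$ such that $f(x)$ lies on the corresponding component and on no
other. Take a small holomorphic disc in $f^{-1}(U)$, centered at $x$, that
meets $f^{-1}(\Delta)$ only at $x$. The equation of the component vanishes on
this disc to some order $m\geq1$ at $x$. The boundary of the disc is therefore
mapped by $f$ to $\gamma^m$. It is null-homotopic in $X$, so $\mu(\gamma)^m=1$.
\end{proof}

Let $\wh X\longrightarrow X$ be the Galois covering with $\pi_1(\wh X)=M$. Its
deck group is $Q$.

\begin{prop}\label{stein}
The map $\wh X\longrightarrow B$ factors through a proper surjective
holomorphic map $\wh f:\wh X\longrightarrow\wh B$, with connected fibers, to a
normal complex space. The following hold:
\begin{enumerate}
\item $Q$ acts properly discontinuously on $\wh B$ with quotient $B$, and
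$\wh f$ is equivariant.
\item The preimage $\wh B^0$ of $B^0$ is the covering of $B^0$ defined by
$\ker\mu$. The kernel of the action of $Q$ on $\wh B$ is $\Phi$.
\item The map $\wh f$ is a submersion over $\wh B^0$. For $z\in\wh B^0$, the
fundamental group of $\wh F_z=\wh f^{-1}(z)$ surjects onto $\pi_1(\wh X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U$ be adapted. By Lemma \ref{local}, each component of the preimage of $U$
in $\wh X$ is a finite covering of $f^{-1}(U)$. It is thus proper over $U$, and
has a Stein factorization through a normal space finite over $U$. Stein
factorization is unique and commutes with restriction to open subsets of $U$.
Hence these factorizations glue to a map $\wh f:\wh X\longrightarrow\wh B$, and
the action of $Q$ descends to $\wh B$. The points of $\wh B$ are the connected
components of the fibers of $\wh X\longrightarrow B$.

The group $Q$ permutes the components over $U$ transitively, with finite
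stabilizers, so it acts properly discontinuously on $\wh B$. The fibers of $f$
are connected, so the finite map $\wh B/Q\longrightarrow B$ is bijective. It is
an isomorphism because $B$ is smooth. This proves (1).

Let $\wh X^0$ be the preimage of $X^0$. It is connected, and
$\wh X^0\longrightarrow B^0$ is a differentiable fiber bundle. Hence
$\wh B^0\longrightarrow B^0$ is the covering defined by the image of
$\pi_1(\wh X^0)$, and $\wh f$ is a submersion over $\wh B^0$. This image lies
in $\ker\mu$. Conversely, an element of $\ker\mu$ lifts to an element of
$\pi_1(X^0)$ whose image in $G$ lies in $N$. After multiplying the lift by an
element of $\pi_1(F)$, its image in $G$ is trivial, and then it belongs to
$\pi_1(\wh X^0)$. So the deck group of $\wh B^0$ is $G/N=Q/\Phi$, which gives
(2). Finally, $\wh F_z$ is the covering of a smooth fiber $F$ defined by the
preimage of $M$ in $\pi_1(F)$. This preimage surjects onto $M$ because
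$M\subset N$.
\end{proof}

Apply Theorem \ref{res} to $\wh B^0\subset\wh B$, and call the resulting
manifold $Z$. It contains $\wh B^0$ as the complement of a normal crossing
divisor, and $Q$ acts on it properly discontinuously and cocompactly.

\begin{lemma}\label{sc}
The manifold $Z$ is simply connected.
\end{lemma}

\begin{proof}
As $Z\longrightarrow\wh B$ is a proper modification, $\wh f$ lifts to a
holomorphic map $\varphi:\wh X\setminus I\longrightarrow Z$, where $I$ is an
analytic set of codimension at least two disjoint from $\wh X^0$. Both of the
maps
$$
\pi_1(\wh X^0)\,\longrightarrow\,\pi_1(\wh B^0)\,\longrightarrow\,\pi_1(Z)
$$
are surjective, so $\varphi_*$ is surjective. On the other hand,
$\pi_1(\wh X\setminus I)=\pi_1(\wh X)$ is generated by loops in a single fiber
$\wh F_z$, by Proposition \ref{stein}(3). Since $\varphi$ is constant on this
fiber, $\varphi_*$ is trivial.
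\end{proof}

We now have to get rid of the stabilizers. The tangent bundle detects all of
their elements except those of $\Phi$. To detect these we use Lemma
\ref{model}(3).

\begin{lemma}\label{bundle}
There is a $Q$-equivariant holomorphic vector bundle $\mathcal F$ on $Z$, of
rank at least two, such that no nontrivial element of $Q$ fixing a point
$z\in Z$ acts on $\mathcal F_z$ as a scalar.
\end{lemma}

\begin{proof}
Consider the fiber product
$$
\Lambda\,=\,\{(\gamma,q)\in\pi_1(B^0)\times Q\,\mid\,\mu(\gamma)=q\Phi\}\, .
$$
It is an extension of $\pi_1(B^0)$ with kernel $\Phi$. Let $\Lambda_j$ be the
preimage of $\Pi_j$. Then $\Lambda_0=\Phi$ is finite, and $\Lambda_j$ is a
semidirect product of $\Lambda_{j-1}$ with a finitely generated free group. A
semidirect product of residually finite groups is residually finite if the
normal factor is finitely generated \cite{mal}. By induction, $\Lambda$ is
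residually finite. So there is a representation
$\Lambda\longrightarrow\GL_r(\C)$, with finite image, that is faithful on
$\Phi$.

Let $\wt B^0$ be the universal cover of $B^0$, and let $\Lambda$ act diagonally
on $\wt B^0\times\C^r$. The kernel $K$ of the surjection
$\Lambda\longrightarrow Q$ is $\ker\mu\times\{1\}$. It acts freely on $\wt B^0$
with quotient $\wh B^0$. Thus $(\wt B^0\times\C^r)/K$ is a $Q$-equivariant flat
bundle on $\wh B^0$, and $\Phi$ acts faithfully on each of its fibers. Let
$\mathcal E$ be its canonical extension to $Z$, that is, the unique extension
on which the connection has logarithmic poles and residues with eigenvalues in
$[0,1)$ \cite[Proposition II.5.4]{del1}. By uniqueness, $\mathcal E$ is
$Q$-equivariant. An element of $\Phi$ acts on $\mathcal E$ as a bundle
automorphism of finite order, so the multiplicities of its eigenvalues are
constant on $Z$. Hence $\Phi$ acts faithfully on every fiber of $\mathcal E$.

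Put $\mathcal F=\OO_Z\oplus TZ\oplus\mathcal E$. Suppose that $q$ fixes $z$ and
acts on $\mathcal F_z$ as a scalar. The first summand shows that the scalar is
$1$. As $q$ has finite order and acts trivially on $T_zZ$, it acts trivially on
$Z$. Therefore $q\in\Phi$, and the third summand shows that $q=1$.
\end{proof}

The last step is a relative form of the Godeaux--Serre construction \cite{ser}.
Kresch and Vistoli \cite{kv} use it in the same way for quotient stacks.

\begin{theorem}\label{surface}
There are a smooth projective surface $S$ with $\pi_1(S)=Q$ and a
$Q$-equivariant holomorphic map $\wt S\longrightarrow Z$ whose image meets
$\wh B^0$.
\end{theorem}

\begin{proof}
Let $P\longrightarrow Z$ be the bundle of lines in $\mathcal F^{\oplus3}$. It
is simply connected by Lemma \ref{sc}. The action of $Q$ on $P$ is properly
discontinuous and cocompact, so $P/Q$ is a compact normal complex space.

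We check that $P/Q$ is projective. The map $P\longrightarrow\wh B$ is composed
of a projective bundle and finitely many blow-ups, and each of these maps has a
$Q$-equivariant relatively ample line bundle. By cocompactness, a tensor
product $\mathcal L$ of suitable powers of their pullbacks is ample on every
fiber of $P\longrightarrow\wh B$. The stabilizers of points of $P$ have bounded
order, so a power of $\mathcal L$ descends to a line bundle on $P/Q$. Each
fiber of $P/Q\longrightarrow B$ is the image of a fiber of
$P\longrightarrow\wh B$ under a finite map. Hence the descended bundle is ample
relative to $B$. Since $B$ is projective, so is $P/Q$.

Let $\Sigma\subset P$ be the set of points with nontrivial stabilizer. It is a
closed analytic subset. If $q\neq1$ fixes $z\in Z$, then by Lemma \ref{bundle}
every eigenspace of $q$ in $\mathcal F_z^{\oplus3}$ has codimension at least
three. So $\Sigma$ has codimension at least three in $P$. It follows that
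$P\setminus\Sigma$ is simply connected, and that $(P\setminus\Sigma)/Q$ is a
smooth quasiprojective variety with fundamental group $Q$.

Let $S$ be a general two-dimensional linear section of $P/Q$. It misses
$\Sigma/Q$ and meets the preimage of $B^0$. By Theorem \ref{lef}, it is a
smooth projective surface with fundamental group $Q$, and its preimage in $P$
is its universal cover. The projection of this preimage to $Z$ is the required
map.
\end{proof}

\section{The Abelian Kernel}\label{se-ker}

Let $R$ be the kernel of $M\longrightarrow H_1(M,\Q)$. It is characteristic in
$M$, hence normal in $G$. Put $A=M/R$ and $\Gamma=G/R$. Since $M$ is finitely
generated, $A$ is a free abelian group of finite rank, and we have an exact
sequence
\begin{equation}\label{ext}
1\,\longrightarrow\, A\,\longrightarrow\,\Gamma\,\longrightarrow\, Q
\,\longrightarrow\,1\, .
\end{equation}
In this section we assume that $A\neq0$. The smooth fibers of $f$ then have
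dimension $d\geq1$. We fix a K\"ahler form $\kappa$ on $X$, and use the same
letter for its pullback to $\wh X$.

\subsection{The extension class}

For smooth families of tori, a version of the next result is part of the
argument of \cite{cla}. The proof below is not affected by singular fibers.

\begin{prop}\label{split}
There is a crossed homomorphism $c:\Gamma\longrightarrow A_\Q$ whose
restriction to $A$ is the inclusion.
\end{prop}

\begin{proof}
Let $e\in H^2(Q,A_\Q)$ be the rational class of the extension \eqref{ext}. In
the exact sequence
$$
H^1(\Gamma,A_\Q)\,\longrightarrow\,\Hom_Q(A,A_\Q)\,\longrightarrow\,
H^2(Q,A_\Q)\,\longrightarrow\, H^2(\Gamma,A_\Q)\, ,
$$
the inclusion of $A$ is sent to $\pm e$. So we have to prove that $e=0$. The
sequence also shows that the pullback of $e$ to $\Gamma$ vanishes. Hence so
does its pullback to $X$.

Let $S$ be as in Theorem \ref{surface}, and let $S^0\subset S$ be the preimage
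of $B^0$, a dense Zariski open set. The group $Q$ acts freely on
$\wh X\times_{\wh B}\wt S$. The quotient is proper over $S$, and over $S^0$ it
is a smooth family with connected fibers $\wh F_z$. Let $W$ be a resolution of
the closure of this smooth family, unchanged over $S^0$. It is a compact
complex manifold of dimension $d+2$, with holomorphic maps
$$
X\,\stackrel{p}{\longleftarrow}\,W\,\stackrel{g}{\longrightarrow}\,S\, .
$$
By construction, the principal $Q$-bundles $p^*\wh X$ and $g^*\wt S$ are
isomorphic. Therefore, if $e_S\in H^2(S,A_\Q)$ denotes the pullback of $e$,
then $g^*e_S=0$.

Suppose that $e_S\neq0$. By Poincar\'e duality with local coefficients, there
is a class $y\in H^2(S,A_\Q^*)$ such that $e_S\cup y\in H^4(S,\Q)$ is nonzero.
Represent $e_S\cup y$ by a form with compact support in $S^0$. Integration
along the fibers gives
$$
\int_W g^*(e_S\cup y)\wedge p^*\kappa^d\,=\,
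\Big(\int_{\wh F_z}\kappa^d\Big)\Big(\int_S e_S\cup y\Big)\,\neq\,0\, ,
$$
which contradicts $g^*e_S=0$. Thus $e_S=0$. A $K(Q,1)$ is obtained from $S$ by
attaching cells of dimension at least three, so
$H^2(Q,A_\Q)\longrightarrow H^2(S,A_\Q)$ is injective. Hence $e=0$.
\end{proof}

\begin{cor}\label{index}
The group $\Gamma$ is isomorphic to a subgroup of finite index in
$A\rtimes Q$.
\end{cor}

\begin{proof}
Choose an integer $m\geq1$ such that $mc$ maps a finite generating set of
$\Gamma$ into $A$. By the cocycle identity, $mc(\Gamma)\subset A$. The map
$\gamma\mapsto(mc(\gamma),\gamma A)$ is a homomorphism from $\Gamma$ to
$A\rtimes Q$. It is multiplication by $m$ on $A$, and it induces the identity
on $Q$. So it is injective, and its image has finite index.
\end{proof}

\subsection{The Hodge structure}

Put $H=\Hom(A,\R)=H^1(\wh X,\R)$. For $z\in\wh B^0$, the restriction map
$H\longrightarrow H^1(\wh F_z,\R)$ is injective by Proposition \ref{stein}(3),
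and we regard $H$ as a subspace of $H^1(\wh F_z,\R)$. Define an alternating
form on $H$ by
$$
\Omega(v,w)\,=\,\int_{\wh F_z}v\wedge w\wedge\kappa^{d-1}\, .
$$
Since $\wh B^0$ is connected, the fibers $\wh F_z$ are homologous in $\wh X$.
So $\Omega$ does not depend on $z$, and it is $Q$-invariant.

\begin{prop}\label{hodge}
For every $z\in\wh B^0$, the subspace $H$ is a real Hodge substructure of
$H^1(\wh F_z,\R)$. The form $\Omega$ is symplectic, and
$$
L_z\,:=\,H_\C\cap H^{1,0}(\wh F_z)\,\in\,\Sieg(H,\Omega)\, .
$$
\end{prop}

\begin{proof}
Let $H_0$ be the sum of all simple $Q$-submodules of $H_\C$. It is stable under
complex conjugation. We first prove that $H_0$ is a Hodge substructure.

A finite dimensional complex $Q$-module $V$ defines a flat bundle on $X$ that
is trivial on $\wh X$. A class in $H^1(X,V)$ pulls back to a $Q$-invariant
element of $H_\C\otimes V$, that is, to a $Q$-linear map
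$V^*\longrightarrow H_\C$. Call the image of this map the {\it span} of the
class. If the class is represented by a closed form, then its span is generated
by the classes of the components of this form in a flat frame on $\wh X$. When
$V$ is semisimple, the span is contained in $H_0$.

Now take $V=H_0^*$, which is a semisimple quotient of $A_\C$. Composing the
crossed homomorphism of Proposition \ref{split} with
$G\longrightarrow\Gamma$ and with $A_\Q\longrightarrow V$, we obtain a class in
$H^1(G,V)=H^1(X,V)$ whose span is exactly $H_0$. Choose a metric on $V$ and a
representative $\alpha+\beta$ of this class as in Theorem \ref{harm}, where
$\alpha$ has type $(1,0)$ and $\beta$ has type $(0,1)$. Separating types, we
get
\begin{align*}
\theta\wedge\alpha&=0\, , & \bar\partial\alpha+\theta\wedge\beta&=0\, , &
\bar\partial\beta&=0\, ,\\
\partial\alpha&=0\, , & \partial\beta+\bar\theta\wedge\alpha&=0\, , &
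\bar\theta\wedge\beta&=0\, .
\end{align*}
These equations imply that $\nabla^-(\alpha-\beta)=0$. The monodromy of
$\nabla^-$ is the conjugate dual of $V$, which is again a semisimple
$Q$-module. So the class of $\alpha-\beta$ for the connection $\nabla^-$ has
span contained in $H_0$.

The metric defines a pluriharmonic map from $\wh X$ to a simply connected
symmetric space of nonpositive curvature. Its restriction to the compact
K\"ahler manifold $\wh F_z$ is harmonic, hence constant. Thus $\nabla$ and
$\nabla^-$ agree on $\wh F_z$. Choose a flat frame on $\wh F_z$. It extends to
a $\nabla$-flat frame on $\wh X$, and also to a $\nabla^-$-flat frame. Let
$\alpha_j$ and $\beta_j$ be the components of $\alpha|_{\wh F_z}$ and
$\beta|_{\wh F_z}$ in the chosen frame. The forms $\alpha_j+\beta_j$ are
closed, and their classes generate $H_0$. The forms $\alpha_j-\beta_j$ are
closed, and their classes lie in $H_0$. Therefore $H_0$ is generated by the
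classes of the closed $(1,0)$-forms $\alpha_j$ and the closed $(0,1)$-forms
$\beta_j$. So $H_0$ is a Hodge substructure.

By the Hodge--Riemann relations, $\Omega$ is nondegenerate on $H_0$. Hence
$H_\C=H_0\oplus H_0^\perp$ as $Q$-modules. By the definition of $H_0$, the
finite dimensional module $H_0^\perp$ has no simple submodule, so it is zero.
Thus $H_0=H_\C$. The Hodge--Riemann relations now also show that $L_z$ is a
positive Lagrangian subspace.
\end{proof}

The form $\Omega$ comes from a K\"ahler class and need not be rational. We
correct this by changing the Hodge structures while keeping the monodromy, an
idea that is used for families of tori in \cite{cce,cla}.

\begin{prop}\label{period}
There are a $Q$-invariant rational symplectic form $\Omega'$ on $H$ and a
$Q$-equivariant holomorphic map $Z\longrightarrow\Sieg(H,\Omega')$.
\end{prop}

\begin{proof}
Over $\wh B^0$, the spaces $L_z$ are the kernels of the map of holomorphic
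vector bundles $H_\C\otimes\OO\longrightarrow R^1\wh f_*\OO_{\wh X}$, and they
have constant dimension. So $z\mapsto L_z$ is a holomorphic map
$\wh B^0\longrightarrow\Sieg(H,\Omega)$. It is equivariant because each
$q\in Q$ maps $\wh F_z$ biholomorphically onto $\wh F_{qz}$.

Identify $\Sieg(H,\Omega)$ with the symmetric matrices of norm less than one.
By Riemann's extension theorem, our map extends to a holomorphic map from $Z$
to the matrices of norm at most one. The norm of the extension is
plurisubharmonic and is less than one on $\wh B^0$. By the maximum principle it
is less than one everywhere. We thus have a holomorphic map
$Z\longrightarrow\Sieg(H,\Omega)$, which is equivariant by continuity.

The group $Q$ acts on $H$ by integral matrices, so the space of invariant
alternating forms is defined over $\Q$. Choose a rational invariant alternating
form $\Omega'$ close to $\Omega$, and write $\Omega'(v,w)=\Omega(Tv,w)$. The
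operator $T$ is close to the identity and commutes with $Q$. As both forms are
alternating, $\Omega(Tv,w)=\Omega(v,Tw)$. The square root $u$ of $T$ given by
the binomial series is invertible, commutes with $Q$, and satisfies
$\Omega(uv,w)=\Omega(v,uw)$. Consequently
$$
\Omega'(v,w)\,=\,\Omega(uv,uw)\, .
$$
So $\Omega'$ is symplectic, and $L\mapsto u^{-1}L$ is a $Q$-equivariant
biholomorphism from $\Sieg(H,\Omega)$ to $\Sieg(H,\Omega')$. Composing with it
gives the required map.
\end{proof}

\section{Projective Groups}

\subsection{Realization by abelian schemes}

We can now prove Theorem \ref{th-b}.

\begin{theorem}\label{quot}
Let $f:X\longrightarrow B$ be a fibration with fiber group
$N\subset G=\pi_1(X)$. Let $M$ be a subgroup of finite index in $N$ that is
normal in $G$, and let $R$ be the kernel of $M\longrightarrow H_1(M,\Q)$. Then
$G/R$ is projective.
\end{theorem}

\begin{proof}
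Let $S$ be the surface of Theorem \ref{surface}. If $A=M/R$ is trivial, then
$G/R=Q=\pi_1(S)$. Otherwise, compose $\wt S\longrightarrow Z$ with the map of
Proposition \ref{period}. Theorem \ref{absch} gives an abelian scheme over $S$
whose total space is a smooth projective variety with fundamental group
$A\rtimes Q$. By Corollary \ref{index}, a finite \'etale cover of this variety
has fundamental group $G/R$.
\end{proof}

\begin{cor}\label{vab}
Let $f:X\longrightarrow B$ be a fibration with fiber group
$N\subset G=\pi_1(X)$, and let $\rho$ be a homomorphism from $G$ to any group
such that $\rho(N)$ is virtually abelian. Then $\rho$ factors through a
quotient of $G$ that is projective. In particular, if $N$ is virtually abelian,
then $G$ is projective.
\end{cor}

\begin{proof}
The finitely generated group $\rho(N)$ has a free abelian subgroup of some
finite index $k$. The intersection $A'$ of all its subgroups of index $k$ is
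free abelian, characteristic and of finite index. So $M=N\cap\rho^{-1}(A')$ is
normal in $G$ and has finite index in $N$. Since $\rho(M)$ is torsion-free
abelian, $\rho$ is trivial on the kernel $R$ of $M\longrightarrow H_1(M,\Q)$.
Now apply Theorem \ref{quot}. For the last assertion, let $\rho$ be the
identity of $G$.
\end{proof}

\subsection{The main theorem}\label{se-main}

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold. Then $\pi_1(X)$ is isomorphic to the
fundamental group of a smooth complex projective variety. This variety can be
chosen to be a surface defined over a number field.
\end{theorem}

\begin{proof}
After blowing up $X$, let $f:X\longrightarrow B$ be an algebraic reduction. By
Theorem \ref{special}(1), some smooth fiber $F$ is special. By Theorem
\ref{abel}, the group $\pi_1(F)$ is virtually abelian, and hence so is the
fiber group. Corollary \ref{vab} gives a smooth projective variety $Y$ with
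$\pi_1(Y)\cong\pi_1(X)$.

Applying Theorem \ref{lef} to $Y\times\PP^2$, we may assume that $Y$ is a
surface. By spreading out its equations, we realize $Y$ as a complex fiber of a
smooth projective family over a smooth variety defined over $\overline\Q$. By
Ehresmann's theorem, the fiber over any $\overline\Q$-point is diffeomorphic
to $Y$.
\end{proof}

\subsection{Examples}\label{se-ex}

In the following cases Corollary \ref{vab} applies without Theorem \ref{abel}.
Here $X$ is a compact K\"ahler manifold.

\begin{itemize}
\item Suppose that $a(X)\geq\dim X-3$. The smooth fibers of an algebraic
reduction have dimension at most three. By parts (1) and (3) of Theorem
\ref{special}, the fiber group is virtually abelian, so $\pi_1(X)$ is
projective. This includes both of the cases from \cite{chl} mentioned in the
introduction, as well as every K\"ahler fourfold with a nonconstant meromorphic
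function.

\item Suppose that the canonical bundle of $X$ is semiample. A suitable
multiple of it defines a fibration whose smooth fibers have torsion canonical
bundle. These fibers have virtually abelian fundamental group \cite{bea}, so
$\pi_1(X)$ is projective.

\item Let $\rho:\pi_1(X)\longrightarrow\GL_r(\C)$ be any representation. By
parts (1) and (2) of Theorem \ref{special}, the fiber group of an algebraic
reduction has virtually abelian image under $\rho$. So $\rho$ factors through a
projective quotient of $\pi_1(X)$. When $\rho$ is faithful, this is the theorem
of Claudon \cite{cla}.
\end{itemize}

\end{document}
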